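# Mixing for the hyperbolic Φ⁴₂ model with a heat bath on an arbitrary open set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the renormalized cubic wave equation on the two-dimensional torus, with a friction and a space-time white noise that act only in an open set. We prove that the Gibbs measure is mixing for every nonempty open set and every positive coupling constant. No geometric control condition is required. The result follows from a unique continuation theorem for measurable observables of the Hamiltonian flow: an observable which, for a long enough time, does not depend on the momentum in an open set is constant. The proof tests the linearized equation against beams built from the high frequencies of the thermal field itself.

## 1. Introduction

This paper deals with the long time behavior of the stochastic wave equation

$$
\partial_t^2\varphi+\gamma(x)\partial_t\varphi+(1-\Delta)\varphi+\lambda{:}\varphi^3{:}=\sqrt{2\gamma(x)}\,\xi,\qquad x\in\mathbb T^2. \tag{1.1}
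$$

Here $\lambda>0$, $\xi$ is a space-time white noise and ${:}\varphi^3{:}$ is the Wick cube. The friction and the noise model a heat bath at unit temperature, in contact with the field on the open set $O=\{\gamma>0\}$. Outside $O$ the dynamics is Hamiltonian. The question is whether such a bath brings the whole field to equilibrium, however small $O$ is.

**Gibbs measure.** Write $\pi=\partial_t\varphi$. For every $\gamma$, the equation formally preserves

$$
\mu\propto\exp\Big(-\int_{\mathbb T^2}\frac{\pi^2+|\nabla\varphi|^2+\varphi^2}{2}+\frac\lambda4{:}\varphi^4{:}\Big)\,d\varphi\,d\pi .
$$

Under $\mu$, the field $\varphi$ is a distribution of slightly negative regularity and $\pi$ is a white noise.

**Dissipation.** The $L^2(\mu)$ norm of an observable decreases only through its dependence on the momentum in $O$. Suppose that an observable $h$ is never dissipated. If $h$ were differentiable, then $w(t,x)=\delta h/\delta\pi(t,x)$ would satisfy

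$$
\big(\partial_t^2+1-\Delta+3\lambda{:}\varphi^2{:}\big)w=0,\qquad w=0\ \text{ on }\ \mathbb R\times O, \tag{1.2}
$$

and one would like to conclude that $w=0$.

There are two obstacles. First, unique continuation from an arbitrary open set holds for potentials that are analytic in time [Ta], but its local form fails for general smooth potentials [AB]. The potential in (1.2) is not even a function. Second, $h$ is only measurable, so $w$ need not exist.

**State of the art and contributions.** The Gibbs dynamics was constructed in [OT] for $\gamma=0$ and in [GKOT] for constant $\gamma>0$. For constant friction, Tolomeo [To] proved ergodicity, and Barashkov, Di Gesù and Laarne [BDL] recently proved exponential convergence in $L^2(\mu)$. These are the closest earlier results. Both use friction and noise on the whole torus.

Baths acting on part of a system are classical for oscillator chains [EPR]. For nonlinear waves with regular noise, exponential mixing is known for finite rank forcing under a saturation condition [LL], and for localized damping under a geometric condition [LWXZZ]. In the deterministic theory, stabilization relies on geometric control [BLR, DLZ], or on geometries in which the linear decay is fast enough [JL].

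To our knowledge, the ergodicity of (1.1) was open for every $\gamma$ vanishing on an open set, even under geometric control. We prove mixing for every nonzero smooth $\gamma\ge0$.

The proof makes use of the roughness of $\varphi$. Informally, a high frequency thermal wave travelling from $O$ to $O$ records the integral of $\varphi w$ along its ray. Averaging over many such waves shows that this integral vanishes. A second average shows that the ray integrals of $w$ vanish, and then so do those of ${:}\varphi^2{:}\,w$, by (1.2). Since ${:}\varphi^2{:}$ decorrelates along each ray, a third average isolates a single point and gives $w=0$. We carry out these steps in a weak form in which $h$ is never differentiated.

Several ideas come from inverse problems: the light ray transform detects spacelike frequencies [St], a nonlinearity can give access to information that linear waves do not provide [KLU], and correlations of random waves or rough potentials self-average [BGP, LPS]. No theorem from these works is used.

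## 2. Setting and main results

### 2.1 Notations

The torus $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ carries the normalized Lebesgue measure, and $\langle f,g\rangle=\int fg$. We set

$$
A=1-\Delta,\quad \Box=\partial_t^2+A,\quad e_p=e^{ip\cdot x},\quad \omega_p=\sqrt{1+|p|^2},\quad \hat p=p/|p|.
$$

States are denoted by $Z=(\varphi,\pi)$. We write $\mathcal H^\sigma=H^\sigma\times H^{\sigma-1}$ and $C^{-\kappa}=B^{-\kappa}_{\infty,\infty}$. The free wave group is $S(t)$. The projection on frequencies $|p|\le N$ is $\Pi_N$, and $\varphi_N=\Pi_N\varphi$.

### 2.2 Gibbs measure

Under $\mu_0$, the fields $\varphi$ and $\pi$ are independent centered Gaussians with covariances $A^{-1}$ and $\mathrm{Id}$. Wick products are taken with respect to $\mu_0$. We use the following standard facts [Si, DD, OT]. For $j\le4$, $\kappa\in(0,1)$ and $2\le r<\infty$,

$$
\|{:}\varphi_N^j{:}\|_{L^r(\mu_0;C^{-\kappa})}\lesssim_\kappa r^{j/2},\qquad
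\|{:}\varphi^j{:}-{:}\varphi_N^j{:}\|_{L^r(\mu_0;C^{-\kappa})}\lesssim_{r,\kappa} N^{-\kappa/2}. \tag{2.1}
$$

Let $\mu_N$ be the probability measure proportional to $\exp(-\frac\lambda4\int{:}\varphi_N^4{:})\mu_0$. Its density converges in every $L^r(\mu_0)$, $r<\infty$, to a positive density, which defines $\mu$. Thus $\mu_N\to\mu$ in total variation, and (2.1) also holds under $\mu$ and uniformly under the truncated measures. We also use the product estimate

$$
\|Vu\|_{H^{-2\kappa}}\lesssim\|V\|_{C^{-\kappa}}\|u\|_{H^{2\kappa}}. \tag{2.2}
$$

### 2.3 Heat bath

**Assumption 2.1.** The function $\gamma$ is smooth, nonnegative and not identically zero.

As in [Bo, DD], a solution of (1.1) is a sum $\varphi=z+v$. Here $z$ solves the equation with $\lambda=0$, with the same data and noise. The remainder satisfies $(v,\partial_tv)\in C([0,\infty);\mathcal H^{3/4})$, has zero data, and solves

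$$
\Box v+\gamma\partial_tv+\lambda\big({:}z^3{:}+3{:}z^2{:}v+3zv^2+v^3\big)=0 .
$$

Proposition 3.1 gives a unique global solution for $\mu$-almost every datum. It also covers $\gamma=0$, in which case we denote the flow by $\Phi_t$, $t\in\mathbb R$.

**Definition 2.2.** A measurable function $h$ *ignores* an open set $O$ if $h(\varphi,\pi+b)=h(\varphi,\pi)$ holds $\mu$-a.e. for every real $b\in C_c^\infty(O)$.

For $h\in L^2(\mu)$, invariance under all real multiples of a smooth $b$ is equivalent to

$$
\mathbb E_\mu\big[h\,(X\langle b,\pi\rangle-\partial_{(0,b)}X)\big]=0 \tag{2.3}
$$

for all polynomials $X$ in smooth linear functionals of $Z$. To see this, expand $h$ in Hermite polynomials of $\langle b,\pi\rangle$ and use that polynomials in the remaining variables are dense.

### 2.4 Main results

Our first result concerns the Hamiltonian flow.

**Theorem 2.3 (Unique continuation).** Let $\lambda>0$ and let $O\subset\mathbb T^2$ be open and nonempty. There is $T_O<\infty$, depending only on $O$, with the following property. If $h\in L^\infty(\mu)$ and $h\circ\Phi_t$ ignores $O$ for all $|t|\le T_O$, then $h$ is constant.

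The second answers the question raised in the introduction.

**Theorem 2.4 (Mixing).** Let $\lambda>0$ and let $\gamma$ satisfy Assumption 2.1. Then $\mu$ is invariant for (1.1), and the stationary solution satisfies

$$
\lim_{t\to\infty}\mathbb E\big[g(Z(0))f(Z(t))\big]=\mu(g)\mu(f)\qquad\text{for all }f,g\in L^2(\mu).
$$

Taking for $g$ a density, and approximating it in $L^1$, one obtains $\mathbb P(Z(t)\in B)\to\mu(B)$ for every Borel set $B$ and every initial law absolutely continuous with respect to $\mu$. In particular, $\mu$ is the only invariant law in this class. By the ergodic theorem, the time average of any $f\in L^1(\mu)$ converges almost surely to $\mu(f)$.

### 2.5 Particular cases and extensions

Theorem 2.3 applies to every bounded function of a first integral. This gives the following statement, with no regularity assumption.

**Corollary 2.5.** A measurable first integral of $\Phi_t$ that ignores a nonempty open set is constant.

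It also applies to other local thermostats.

**Corollary 2.6 (Andersen thermostat).** Let $O$ be open and nonempty. Follow $\Phi_t$ and, at the times of a Poisson process, replace $\pi|_O$ by an independent white noise. Then $\mu$ is mixing for the resulting process.

### 2.6 Outline

Section 3 constructs the dynamics and differentiates the Hamiltonian flow. Section 4 gives the weak form of (1.2) and identifies a class of negligible random forces. Section 5 performs the three averages and proves the main results.

## 3. Existence, uniqueness and differentiability of the flow

### 3.1 Construction

For $c\in[0,1]$, consider on the range of $\Pi_N$ the system

$$
d\varphi=\pi\,dt,\qquad d\pi=-\big(A\varphi+\lambda\Pi_N{:}\varphi_N^3{:}+c\,\Pi_N(\gamma\pi)\big)dt+\Pi_N(\sqrt{2c\gamma}\,dW), \tag{3.1}
$$

where $W$ is a cylindrical Wiener process. Its solution $Z^N=(\varphi^N,\pi^N)$ with datum $\Pi_NZ$ is global, by the energy balance, and preserves the marginal of $\mu_N$.

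The generator is $\mathcal L_N+c\mathcal S_N$. In $L^2(\mu_N)$, the Hamiltonian part $\mathcal L_N$ is skew-symmetric, and $-\mathcal S_N$ has the Dirichlet form

$$
\mathcal E_N(f)=\mathbb E_{\mu_N}\|\sqrt\gamma\,\nabla_\pi f\|_{L^2}^2 .
$$

We denote the semigroup by $P^{N,c}_t$. It satisfies the usual $L^2$ energy identities, as one checks with cutoffs depending on the energy and mollification.

**Proposition 3.1.** For $c\in[0,1]$ and data of law $\mu$, equation (1.1) with friction $c\gamma$ almost surely has a unique global solution, and it preserves $\mu$. It defines a strongly continuous Markov semigroup $P^c_t$ on $L^2(\mu)$. For $c=0$, the same holds for negative times.

Moreover, suppose that (3.1) is solved with parameters $c_N\to c$.

a) The Fourier coefficients of $Z^N(t)$ converge in probability to those of $Z(t)$. The Wick powers of $\varphi^N$ converge in probability in $L^1_{\rm loc}(C^{-\kappa})$.

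b) If $f_N$ are uniformly bounded functions of $\Pi_NZ$ converging in measure to $f$, then $P_t^{N,c_N}f_N\to P^c_tf$ in measure.

*Proof.* *Step 1: The linear part.* Let $z^N$ be the field solving (3.1) with $\lambda=0$, and let $S^N$ be the linear propagator. By Duhamel's formula, $S^N\Pi_N$ is uniformly bounded on each $\mathcal H^\sigma$ on bounded time intervals. It converges in operator norm from $\mathcal H^\sigma$ to $\mathcal H^{\sigma'}$ when $\sigma'<\sigma$. Hence, for data of law $\mu_0$, each Fourier coefficient of $z^N(t)$ converges in mean square to that of $z(t)$.

Since $z^N(t)$ has the law of $\varphi_N$, (2.1) shows that its Wick powers are within $O(M^{-\kappa/2})$ of those of $\Pi_Mz^N(t)$, uniformly in $N\ge M$. Letting $N\to\infty$ and then $M\to\infty$, we find that they converge in probability in $L^1_{\rm loc}(C^{-\kappa})$. This remains true for data of law $\mu$.

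*Step 2: The remainder.* Let $v^N=\varphi^N-z^N$. For data of law $\mu_N$, invariance and (2.1) bound the cubic term of (3.1) in $L^1([0,T];H^{-1/8})$, in expectation. Therefore $(v^N,\partial_tv^N)$ is bounded in probability in $C([0,T];\mathcal H^{7/8})$. Both bounds in probability persist for data of law $\mu$, because $\mu_N\to\mu$ in total variation.

By (2.2) and the Sobolev product rule, the nonlinearity in the equation for $v$ is locally Lipschitz from $H^{3/4}$ to $H^{-1/4}$. Its Lipschitz constant is affine in the $C^{-1/8}$ norms of the Wick powers of $z$. Gronwall's lemma and Step 1 show that $(v^N,\partial_tv^N)$ is Cauchy in probability in $C([0,T];\mathcal H^{3/4})$. The limit gives a solution, and the same estimate gives uniqueness.

*Step 3: Consequences.* Invariance passes to the limit. The Wick powers of $\varphi^N$ converge by the argument of Step 1, using the invariance of $\mu_N$. This proves a).

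Statement b) follows from a) when $f_N=f$ is a bounded continuous function of finitely many modes. The general case follows by approximating $f$ in $L^1(\mu)$ and using invariance. Finally, b) gives the semigroup property, and continuity of the paths gives strong continuity. ∎

### 3.2 The linearized flow

From here until the end of Section 5.4, $Z(t)=\Phi_tZ(0)$ and $Z(0)$ has law $\mu$. Let $V(t)=3\lambda{:}\varphi(t)^2{:}$. Denote by $J_{t,s}$ the propagator, from time $s$ to time $t$, of $\Box u+Vu=0$.

**Lemma 3.2.** Let $\sigma,\sigma'\in(0,1)$ and $r,T<\infty$. Then $\sup_{|s|,|t|\le T}\|J_{t,s}\|_{\mathcal H^\sigma\to\mathcal H^\sigma}$ belongs to $L^r(\mu)$, and

$$
\big\|\,\|J_{t,s}-S(t-s)\|_{\mathcal H^{\sigma'}\to\mathcal H^{\sigma}}\big\|_{L^r(\mu)}\lesssim|t-s|,\qquad |s|,|t|\le T. \tag{3.2}
$$

The same bounds hold for (3.1) with $c=0$, under $\mu_N$ and uniformly in $N$.

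*Proof.* Take $2\kappa=\min(\sigma,\sigma',1-\sigma,1-\sigma',\frac14)$. By (2.2), $V$ is a time-integrable bounded perturbation, so the propagator exists. For $R\ge1$, set

$$
\|u\|_R^2=\|(A+R^2)^{\sigma/2}u\|_{L^2}^2+\|(A+R^2)^{(\sigma-1)/2}\partial_tu\|_{L^2}^2 .
$$

Write the equation as $\partial_t^2u+(A+R^2)u=R^2u-Vu$. Then (2.2) gives

$$
\Big|\frac d{dt}\|u\|_R\Big|\lesssim\big(R+R^{-1/2}\|V(t)\|_{C^{-\kappa}}\big)\|u\|_R .
$$

Let $M=1+\int_{-T}^T\|V\|_{C^{-\kappa}}dt$ and choose $R=M^{2/3}$. We obtain $\|J_{t,s}\|\le C\exp(CM^{2/3})$. This has all moments, since $\|M\|_{L^r}\lesssim r$ by (2.1) and invariance. Duhamel's formula and (2.2) then give (3.2). The projections $\Pi_N$ do not affect the argument. ∎

### 3.3 Derivatives with respect to the momentum

Let $\mathcal P$ be the complex algebra generated by the smooth linear functionals of the states $Z(s)$, $s\in\mathbb R$. For such a functional, put

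$$
D_t\,\ell(Z(s))[f]=\ell\big(J_{s,t}(0,f)\big),
$$

and extend $D_t$ by the Leibniz rule. By Lemma 3.2, $D_tX$ is a continuous linear form on $H^{\sigma-1}$ for each $\sigma\in(0,1)$, and its norm has all moments. Note that $D_t\varphi(t)=0$.

For a finite sum $F=\sum_iX_if_i$, with $X_i\in\mathcal P$ and $f_i\in C^\infty(\mathbb T^2)$, define

$$
D_t^*F=\sum_i\big(X_i\langle f_i,\pi(t)\rangle-D_tX_i[f_i]\big).
$$

We use the two random norms

$$
|F|_t=\|F\|_{L^2}+\|D_tF\|_{\rm HS},\qquad |F|_{t,\infty}=\sup_x\big(|F(x)|+\|D_tF(x)\|_{L^2}\big),
$$

where HS is the Hilbert–Schmidt norm on $L^2(\mathbb T^2)$. They satisfy

$$
|FG|_t\lesssim|F|_{t,\infty}|G|_t,\qquad |F|_t\lesssim|F|_{t,\infty},\qquad |\Pi_KF|_t\le|F|_t .
$$

**Lemma 3.3.** The operator $D_t$ is the Malliavin derivative with respect to the white noise $\pi(t)$, at fixed $\varphi(t)$. Consequently,

$$
\mathbb E|D_t^*F|^2\lesssim\mathbb E|F|_t^2 . \tag{3.3}
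$$

If $h$ is bounded, $h\circ\Phi_{-t}$ ignores $O$, and the $f_i$ are supported in $O$, then $\mathbb E[h(Z(0))D_t^*F]=0$.

*Proof.* By stationarity we may take $t=0$. Given $X\in\mathcal P$, let $X_N$ be the same polynomial evaluated on the flow (3.1) with $c=0$. It is a smooth function of $\Pi_NZ$. By Proposition 3.1 and Gronwall's lemma, $X_N\to X$ and $\nabla_\pi X_N\to D_0X$ in probability, the latter in $L^2(\mathbb T^2)$.

Multiply both by $(d\mu_N/d\mu_0)^{1/2}$, which does not depend on $\pi$. By Lemma 3.2, the products are bounded in every $L^r(\mu_0)$, so they converge in $L^2(\mu_0)$. The first claim follows because the Malliavin derivative is closed.

Thus $D_t^*$ is the Skorokhod integral, and (3.3) is its standard $L^2$ bound [Nu, Section 1.3]. The last claim is Gaussian integration by parts in each direction $f_i$. ∎

## 4. Linearized equation

In this section we fix $T$ and a real $h\in L^\infty(\mu)$ such that

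$$
h\circ\Phi_t\ \text{ ignores } O\ \text{ for all } |t|\le T. \tag{4.1}
$$

We write $h$ for $h(Z(0))$. All test functions are smooth and compactly supported in $(-T,T)\times\mathbb T^2$.

### 4.1 Weak formulation

For a time-dependent family $F(t)$ of sums as in Section 3.3, set

$$
\mathcal W(F)=\int\mathbb E\big[h\,D_t^*F(t)\big]dt .
$$

This replaces $\mathbb E\iint wF$. By (3.3),

$$
|\mathcal W(F)|\lesssim\int\big(\mathbb E|F(t)|_t^2\big)^{1/2}dt. \tag{4.2}
$$

We also need the forces $X{:}\varphi^j{:}u$, which for $j\ge1$ are not in $L^2$. For $j\in\{0,1,2\}$, $X\in\mathcal P$ and a deterministic test function $u$, define

$$
W_j(Xu)=-\int\mathbb E\Big[h\Big(\frac{X}{j+1}\big\langle\partial_tu,{:}\varphi^{j+1}{:}\big\rangle+D_tX\big[{:}\varphi^j{:}u\big]\Big)\Big]dt .
$$

We extend $W_j$ linearly to finite sums. An integration by parts in time shows that $W_0(Xu)=\mathcal W(Xu)$.

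**Lemma 4.1.** Let $X\in\mathcal P$ and let $u$ be a test function.

a) If $u$ is supported in $\mathbb R\times O$, then $W_0(Xu)=0$.

b) One has $W_0(X\Box u)+3\lambda W_2(Xu)=0$.

c) Set $\mathsf N(X)=\|X\|_{L^2(\mu)}+\sup_{|t|\le T}\|D_tX\|_{L^2(\mu;H^{1/2})}$. Then $|W_j(Xu)|\lesssim\mathsf N(X)\|u\|_{C^2}$, and for $K\ge1$,

$$
\big|W_j(Xu)-\mathcal W\big(X\,\Pi_K({:}\varphi_K^j{:}u)\big)\big|\lesssim K^{-1/8}\,\mathsf N(X)\|u\|_{C^2}. \tag{4.3}
$$

*Proof.* Statement a) follows from (4.1) and Lemma 3.3.

In b), the terms multiplying $X$ add up to $\int\langle\partial_tu,\Box\varphi+\lambda{:}\varphi^3{:}\rangle dt=0$. The terms containing $D_tX$ also cancel, because for every $s$,

$$
\int J_{s,t}(0,\Box u+Vu)\,dt=\int\frac d{dt}\big[J_{s,t}(u,\partial_tu)\big]dt=0 .
$$

For c), note that $D_t\varphi_K(t)=0$ and

$$
\int\big\langle\Pi_K({:}\varphi_K^j{:}u),\pi\big\rangle dt=-\frac1{j+1}\int\big\langle\partial_tu,{:}\varphi_K^{j+1}{:}\big\rangle dt .
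$$

It therefore suffices to bound ${:}\varphi^{j+1}{:}-{:}\varphi_K^{j+1}{:}$ and ${:}\varphi^j{:}u-\Pi_K({:}\varphi_K^j{:}u)$ in $L^2(\mu;H^{-1/2})$. By (2.1), these are $O(K^{-1/8})$ and $O(K^{-1/8}\|u\|_{C^1})$. The bound on $W_j$ itself also follows from (2.1). ∎

### 4.2 Gaussian estimates

Let $\Lambda$ be a large parameter and set

$$
\delta=\Lambda^{-1/50}.
$$

A quantity is *polynomially bounded* if it is $O(\Lambda^C)$ for a fixed $C$. We write $Y\prec a$ if $\|Y\|_{L^r(\mu)}\le C_{r,\varepsilon}\Lambda^\varepsilon a$ for all $r<\infty$ and $\varepsilon>0$. All such bounds are uniform for times in $[-T,T]$, and constants never depend on $\Lambda$.

Define

$$
g_p(s)=\frac{e^{is\omega_p}}{\sqrt2}\big(\omega_p\hat\varphi(s,p)+i\hat\pi(s,p)\big).
$$

If $Z(s)$ had law $\mu_0$, these would be independent standard complex Gaussians. The free wave with datum $\Pi_KZ(s)$ at time $s$ is

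$$
z_K^s(t,x)=\sum_{|p|\le K}\frac{g_p(s)e^{i(p\cdot x-\omega_pt)}+\text{c.c.}}{\sqrt2\,\omega_p}. \tag{4.4}
$$

An *index* is a list $\alpha=((q_1,\epsilon_1),\dots,(q_l,\epsilon_l))$ of frequencies and signs, possibly empty. With $g^+=g$ and $g^-=\bar g$, we put

$$
g_\alpha=\prod_i g_{q_i}^{\epsilon_i},\qquad k_\alpha=\sum_i\epsilon_iq_i,\qquad\tau_\alpha=\sum_i\epsilon_i\omega_{q_i}.
$$

In every sum below, the indices have a fixed length $l\le4$ and polynomially bounded frequencies.

**Lemma 4.2.** a) Let $F=\sum_\alpha{:}g_\alpha(s){:}\,f_\alpha$, where the $f_\alpha$ are deterministic and polynomially bounded in $C^1(\mathbb T^2)$. If $\sup_x\sum_\alpha|f_\alpha(x)|^2\le a^2$ with $a\ge\Lambda^{-1}$, then $|F|_{t,\infty}\prec a$.

b) One has $|\varphi_K(t)-z_K^s(t)|_t\prec|t-s|$.

c) Let $d=\big((g_p(t)-g_p(s))/\omega_p\big)_{\Lambda/2\le|p|\le2\Lambda}$. Then $\|d\|_{\ell^2}+\|D_td\|_{\rm HS}\prec\Lambda^{-1/4}$.

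In particular, for polynomially bounded $K$, the fields $z_K^s(t)$, $\varphi_K(t)$ and their Wick squares satisfy $|\cdot|_{t,\infty}\prec1$.

*Proof.* a) Fix $x$ and view $F(x)$ as a polynomial in $Z(s)$. By orthogonality and hypercontractivity of Wiener chaos, $F(x)$ and the norm of its differential on $\mathcal H^1$ are $O(a)$ in every $L^r(\mu_0)$. The same then holds in every $L^r(\mu)$.

The frequencies are at most $\Lambda^C$, so passing from $\mathcal H^1$ to $\mathcal H^{1-\varepsilon}$ costs a factor $\Lambda^{C\varepsilon}$. Lemma 3.2 gives $|F(x)|+\|D_tF(x)\|_{L^2}\prec a$. To take the supremum in $x$, apply

$$
\|f\|_{L^\infty}\lesssim\|f\|_{L^r}^{1-2/r}\|f\|_{W^{1,r}}^{2/r}
$$

with $r$ large, both to $F$ and to $x\mapsto\|D_tF(x)\|_{L^2}$.

b) and c). Let $Y=Z(t)-S(t-s)Z(s)$. By Duhamel's formula and (2.1), $\|Y\|_{\mathcal H^{3/4}}\prec|t-s|$. Moreover,

$$
D_tY[f]=S(t-s)\big(S(s-t)-J_{s,t}\big)(0,f).
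$$

By (3.2), this operator maps $H^{-3/4}$ to $\mathcal H^{3/4}$ with norm $\prec|t-s|$.

The embeddings $L^2\subset H^{-3/4}$ and $\mathcal H^{3/4}\subset\mathcal H^0$ belong to the Schatten class of order $4$. Hence $D_tY:L^2\to\mathcal H^0$ has Hilbert–Schmidt norm $\prec|t-s|$, which proves b).

On frequencies $|p|\ge\Lambda/2$, the second embedding has Schatten norm $O(\Lambda^{-1/4})$. Up to unimodular factors, the entries of $d$ are complex coordinates of $Y$ in $\mathcal H^0$. This proves c). ∎

### 4.3 Negligible forces

Fix $\varrho>0$. An *exit tube* in the unit direction $n$ is a set

$$
\{(t,x):t\le t_*,\ x-tn\in\mathsf D\},
$$

where $\mathsf D$ is an open disc, $t_*+\varrho<T$, and $\mathsf D+tn\subset O$ for all $t\in[t_*,t_*+\varrho]$.

An *amplitude* is a test function $a$ such that $|\partial_t^i\partial_x^\beta a|\le C_{i,\beta}\delta^{-i}$ for all $i$ and $\beta$.

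A test function $f$ is *removable* if it can be written in terms of test functions as

$$
f=\Box u+f_O+r,
$$

where $f_O$ is supported in $\mathbb R\times O$, $\|u\|_\infty+\|r\|_\infty\lesssim\delta^3$, and $u,r$ are polynomially bounded in $C^2$.

Set $R=\delta^{-5}$ and $L=\delta^{-17}$.

**Lemma 4.3.** a) Let $a$ be an amplitude and let $(k,\tau)\in\mathbb Z^2\times\mathbb R$ be polynomially bounded. For every $K$, the function $f=\Pi_K(e^{i(k\cdot x-\tau t)}a)$ is bounded uniformly. It is removable if $\big||\tau|-\omega_k\big|\ge R$.

b) Let $\Lambda/2\le|p|\le2\Lambda$. Let $a$ be supported in an exit tube in the direction $\hat p$, with $\|a\|_{C^i}\lesssim_i L^i$ for all $i$. Then $f=e^{i(p\cdot x-|p|t)}a$ is removable.

*Proof.* a) We have $f=e^{i(k\cdot x-\tau t)}\tilde a$, where $\tilde a$ is a Fourier projection of $a$ in $x$. By Sobolev embedding, $\tilde a$ is again an amplitude. Take $u=f/(\omega_k^2-\tau^2)$. Then

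$$
\Box u-f=\frac{e^{i(k\cdot x-\tau t)}}{\omega_k^2-\tau^2}\big(-2i\tau\partial_t-2ik\cdot\nabla+\partial_t^2-\Delta\big)\tilde a .
$$

Since $|\omega_k^2-\tau^2|\ge R(\omega_k+|\tau|)$, both this function and $u$ are $O(\delta^{-2}/R)=O(\delta^3)$.

b) Let

$$
a_1(t,x)=\int_{-\infty}^ta\big(t',x-(t-t')\hat p\big)\,dt',
$$

so that $(\partial_t+\hat p\cdot\nabla)a_1=a$. For $u_1=\frac{i}{2|p|}e^{i(p\cdot x-|p|t)}a_1$, we find

$$
\Box u_1=f+\frac i{2|p|}e^{i(p\cdot x-|p|t)}\Box a_1=f+O(L^2/\Lambda).
$$

Here $L^2/\Lambda\le\delta^3$. Let $u$ be $u_1$ multiplied by a time cutoff that decreases from $1$ to $0$ on $[t_*,t_*+\varrho]$. The terms containing derivatives of the cutoff are supported in $\mathbb R\times O$. ∎

The next proposition is the main estimate of the paper.

**Proposition 4.4.** Let $X\in\mathcal P$ be fixed and let $K\ge\Lambda^2$ be polynomially bounded. Consider

$$
F=\sum_{\Lambda/2\le|p|\le2\Lambda}\ \sum_\alpha c_{p,\alpha}\,{:}g_p(s)g_\alpha(s){:}\;e^{i(p\cdot x-|p|t)}e^{i(k_\alpha\cdot x-\tau_\alpha t)}a_p(t,x),
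$$

where $\alpha$ has length at most $3$. Assume that:

- the coefficients are deterministic, with $|c_{p,\alpha}|\lesssim\Lambda^{-1}c_\alpha$ and $\sum_\alpha c_\alpha^2\prec1$;
- each $a_p$ is an amplitude supported in an exit tube in the direction $\hat p$, with uniform constants.

Then $\mathcal W(X\Pi_KF)\prec\delta^3$ and $\mathcal W(X\Pi_K\bar F)\prec\delta^3$.

*Proof.* Write $\Pi_KF=\sum c_{p,\alpha}{:}g_pg_\alpha{:}f_{p,\alpha}$. The functions $f_{p,\alpha}$ are uniformly bounded by Lemma 4.3 a).

*Step 1: Most terms are removable.* Suppose that $|k_\alpha|+|\tau_\alpha|\le4L$. Since $K\ge\Lambda^2$, dropping $\Pi_K$ changes $f_{p,\alpha}$ by $O(\Lambda^{-1})$. Lemma 4.3 b) then shows that $f_{p,\alpha}$ is removable.

Now suppose that $|k_\alpha|+|\tau_\alpha|>4L$. By Lemma 4.3 a), $f_{p,\alpha}$ is removable unless

$$
\Big|\,\big||p|+\tau_\alpha\big|-\omega_{p+k_\alpha}\Big|<R. \tag{4.5}
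$$

We claim that, for each such $\alpha$, (4.5) has $O(\delta^6\Lambda^2)$ solutions $p$.

If $|k_\alpha|\le L$, then $|\tau_\alpha|>3L$ and $\big|\omega_{p+k_\alpha}-|p|\big|\le L+1$. In this case (4.5) forces $|p|+\tau_\alpha<0$ and $\big|2|p|+\tau_\alpha\big|\le3L$. This leaves $O(L\Lambda)$ values of $p$, which is enough.

If $|k_\alpha|>L$, attach a unit square to each solution. It suffices to bound the area of the set of $p\in\mathbb R^2$ with $|p|\asymp\Lambda$ and

$$
\Big|\,\big||p|+\tau_\alpha\big|-|p+k_\alpha|\Big|\le R+3 .
$$

For fixed $|p|$, this confines $|p+k_\alpha|$ to an interval of length $O(R)$. The cosine of the angle between $p$ and $k_\alpha$ then lies in an interval of length

$$
O\Big(R\,\frac{|p|+|k_\alpha|}{|p|\,|k_\alpha|}\Big)=O(R/L).
$$

The admissible angles therefore have measure $O(\sqrt{R/L})=O(\delta^6)$. This proves the claim.

The terms not shown to be removable thus satisfy $\sum|c_{p,\alpha}|^2\prec\delta^6$. By Lemma 4.2 a) and (4.2), their contribution is $\prec\delta^3$.

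*Step 2: The removable terms.* Their sum has the form $\Box U+F_O+F_1$. Here $F_O$ is supported in $\mathbb R\times O$, and Lemma 4.2 a) gives

$$
|U|_{t,\infty}+|F_1|_{t,\infty}\prec\delta^3 .
$$

By Lemma 4.1 a), $\mathcal W(XF_O)=0$. By (4.2), $\mathcal W(XF_1)\prec\delta^3$. By Lemma 4.1 b), $\mathcal W(X\Box U)=-3\lambda W_2(XU)$.

The sum $XU$ has polynomially many terms, and the norms appearing in (4.3) are polynomially bounded for each of them. So, if $K'$ is a large enough fixed power of $\Lambda$,

$$
W_2(XU)=\mathcal W\big(X\Pi_{K'}({:}\varphi_{K'}^2{:}U)\big)+O(\Lambda^{-1})\prec\delta^3 .
$$

The bound for $\bar F$ follows by complex conjugation, since $h$ is real. ∎

## 5. Unique continuation and mixing

### 5.1 Geometric setting

Fix $x_0\in\mathbb T^2$ and a unit vector $n_*$ of irrational slope. Let $\nu$ be a unit vector orthogonal to $n_*$. Half-lines in the directions $\pm n_*$ and $\pm\nu$ are dense in the torus. Hence there are times $t_-<-1$ and $t_+,t_1,t_2>1$ such that

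$$
x_0+t_-n_*,\quad x_0+t_+n_*,\quad x_0+t_1\nu,\quad x_0-t_2\nu\ \in O .
$$

Choose $\varrho\in(0,\frac14)$ so that these inclusions persist when the point, the direction and the time each move by at most $2\varrho$. Set

$$
\mathsf D=B(x_0,\varrho),\qquad\Sigma=\{n\in\mathbb S^1:|n-n_*|<\varrho\},\qquad T=1+\max(|t_-|,t_+,t_1,t_2).
$$

Then $\mathsf D$ generates exit tubes in the directions of $\Sigma$, with $t_*=t_++\varrho$. It also generates exit tubes in the directions within $\varrho$ of $\nu$ or $-\nu$, with $t_*=t_1$ or $t_*=t_2$.

Fix $\zeta\in C_c^\infty(t_--\varrho,t_++\varrho)$ equal to $1$ on $[t_-,t_+]$. A *beam* is a function

$$
u(t,x)=\zeta(t)\,b(x-tn),\qquad b\in C_c^\infty(\mathsf D),\quad n\in\Sigma .
$$

Up to a function supported in $\mathbb R\times O$, $\Box u$ is the beam with profile $((n\cdot\nabla)^2+A)b$.

We assume (4.1) with this value of $T$. In the two proofs below, $K\ge\Lambda^2$ is a fixed power of $\Lambda$. It is chosen large enough that (4.3), applied to the sums considered, has total error $O(\Lambda^{-1})$.

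### 5.2 Integrals along rays

**Lemma 5.1.** For every beam $u$, every $X\in\mathcal P$ and every $j\in\{0,1,2\}$, one has $W_j(Xu)=0$.

*Proof.* Let $u=\zeta(t)b(x-tn)$. Let $B=\{p\in\mathbb Z^2:|p-\Lambda n|\le\eta\Lambda\}$, where $\eta>0$ is small enough that $\hat p\in\Sigma$ for all $p\in B$. Define the beams

$$
u_p=\zeta(t)\,(e_pb)(x-t\hat p)=\zeta(t)\,e^{i(p\cdot x-|p|t)}\,b(x-t\hat p),
$$

and set

$$
G^s=\frac{\sqrt2}{|B|}\sum_{p\in B}\omega_p\,g_p(s)\,u_p,\qquad m=\frac{\zeta(t)}{|B|}\sum_{p\in B}e^{i(\omega_p-|p|)t}\,b(x-t\hat p).
$$

By (4.4), $m$ is the Wick contraction of $G^s$ with $z_K^s$, for every $s$. Moreover,

$$
\|m-u\|_{C^2}\le C_b\,(\eta+\Lambda^{-1}). \tag{5.1}
$$

We shall let $\Lambda\to\infty$ at fixed $\eta$, and then let $\eta\to0$.

*Step 1: Self-averaging.* We claim that

$$
W_j(XG^0)-j\,W_{j-1}(Xm)\longrightarrow0\qquad\text{as }\Lambda\to\infty,\quad j=1,2. \tag{5.2}
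$$

The coefficients $\omega_p/|B|$ are $O(\Lambda^{-1})$, so Lemma 4.2 a) gives $|G^s|_{t,\infty}\prec1$. The map $(c_p)\mapsto\sum_pc_pu_p(t)$ is bounded from $\ell^2$ to $L^2$, with norm $O(\sum_k|\hat b(k)|)$. Applying Lemma 4.2 c) twice, we obtain $|G^0-G^s|_t\prec\Lambda^{-1/4}$.

Take a smooth partition of unity $(\chi_i)$ on the support of $\zeta$, with $O(\delta^{-1})$ elements. We require that $\chi_i$ be supported in $|t-s_i|\le\delta$ and that $|\chi_i^{(l)}|\lesssim_l\delta^{-l}$. On the support of $\chi_i$, write $s=s_i$ and $z=z_K^s$. Wick's formula reads

$$
{:}z^j{:}\,G^s={:}z^jG^s{:}+jm\,{:}z^{j-1}{:}.
$$

Therefore

$$
{:}\varphi_K^j{:}\,G^0=jm\,{:}\varphi_K^{j-1}{:}+{:}z^jG^s{:}+\mathcal R,
$$

where

$$
\mathcal R={:}\varphi_K^j{:}(G^0-G^s)+\big({:}\varphi_K^j{:}-{:}z^j{:}\big)G^s+jm\big({:}z^{j-1}{:}-{:}\varphi_K^{j-1}{:}\big).
$$

Since ${:}\varphi_K^2{:}-{:}z^2{:}=(\varphi_K+z)(\varphi_K-z)$, Lemma 4.2 gives $|\mathcal R|_t\prec\delta$. By (4.2), the total contribution of these remainders is $\prec\delta$.

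The function $\chi_i\,{:}z^jG^s{:}$ has the form required in Proposition 4.4. Its amplitudes are $a_p=\chi_i\zeta\,b(x-t\hat p)$, and $c_\alpha$ is the product of the factors $\omega_q^{-1}$ over the $j$ frequencies $|q|\le K$ of $\alpha$. Each window contributes $\prec\delta^3$, so all windows together contribute $\prec\delta^2$. Combined with (4.3), this proves (5.2).

*Step 2: The case $j=1$.* Up to a function supported in $\mathbb R\times O$,

$$
\Box u_p=\zeta(t)\,e^{i(p\cdot x-|p|t)}\,\big[((\hat p\cdot\nabla)^2+A)b\big](x-t\hat p).
$$

Lemma 4.1 and Proposition 4.4, with the empty index, give $W_0(X\Box G^0)\to0$. Since $\lambda\ne0$, Lemma 4.1 b) yields $W_2(XG^0)\to0$. By (5.2), $W_1(Xm)\to0$. By (5.1) and Lemma 4.1 c), letting $\eta\to0$ gives $W_1(Xu)=0$.

*Step 3: The cases $j=0$ and $j=2$.* Step 2 applies to every beam and every coefficient in $\mathcal P$. In particular it applies to $u_p$ and $Xg_p(0)$, so $W_1(XG^0)=0$. By (5.2), $W_0(Xm)\to0$, and as before $W_0(Xu)=0$.

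Finally, $\Box u$ is a beam plus a function supported in $\mathbb R\times O$. Hence $W_0(X\Box u)=0$, and Lemma 4.1 b) gives $W_2(Xu)=0$. ∎

### 5.3 Localization at a point

**Proposition 5.2.** The function $h$ ignores $\mathsf D$.

*Proof.* Fix $X\in\mathcal P$, $b\in C_c^\infty(\mathsf D)$ and $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$. Write

$$
\chi(t/\delta)=\int\tilde\chi(\sigma)e^{-i\sigma t}d\sigma,\qquad\text{where}\quad\int|\sigma\tilde\chi(\sigma)|\,d\sigma\lesssim\delta^{-1}.
$$

*Step 1: Spacelike packets are superpositions of beams.* For a small fixed $\eta>0$, let

$$
B_\pm=\{p\in\mathbb Z^2:|p\mp\Lambda\nu|\le\eta\Lambda\}.
$$

For $p\in B_+$ and $q\in B_-$, put $k=p-q$ and $\tau=\omega_p-\omega_q$. Then $|k-2\Lambda\nu|\le2\eta\Lambda$ and $|\tau|\le2\eta\Lambda$.

The function $\vartheta\mapsto k\cdot(n_*\cos\vartheta+\nu\sin\vartheta)$ is $O(\eta\Lambda)$ at $0$, and its derivative is at least $\Lambda$ for $|\vartheta|\le\frac12$. So if $\eta$ is small, for every $|\sigma|\le\eta\Lambda$ there is a unique $n(\sigma)\in\Sigma$ such that $k\cdot n(\sigma)=\tau+\sigma$. It depends smoothly on $\sigma$, and $|n(\sigma)-n(0)|\lesssim|\sigma|/\Lambda$.

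Define

$$
U_{pq}=\int_{|\sigma|\le\eta\Lambda}\tilde\chi(\sigma)\,\zeta(t)\,(e_kb)\big(x-tn(\sigma)\big)\,d\sigma .
$$

This is an integral of beams. By Lemmas 5.1 and 4.1 c), $W_2(YU_{pq})=0$ for every $Y\in\mathcal P$.

The integrand equals $\tilde\chi(\sigma)e^{-i\sigma t}\zeta(t)e^{i(k\cdot x-\tau t)}b(x-tn(\sigma))$. Replacing $n(\sigma)$ by $n(0)$ in $b$ and extending the integral to $\mathbb R$ costs $O(1/(\delta\Lambda))$. Replacing $b(x-tn(0))$ by $b(x)$ then gives

$$
U_{pq}=e^{i(k\cdot x-\tau t)}\chi(t/\delta)\,b(x)+O\big(\delta\,\mathbf 1_{|t|\le\delta}+\delta^2\big). \tag{5.3}
$$

*Step 2: Correlation with the potential.* Write $g_p=g_p(0)$ and $z=z_K^0$. Set

$$
\beta_{pq}=\frac{\omega_p\omega_q}{|B_+||B_-|}=O(\Lambda^{-2}),
$$

and define

$$
G=\sum_{p,q}\beta_{pq}\,g_p\bar g_q\,U_{pq},\qquad G_2=\sum_{p,q}\beta_{pq}\,g_p\bar g_q\,e^{i(k\cdot x-\tau t)} .
$$

The products $g_p\bar g_q$ are Wick ordered because $p\ne q$, and $\sum\beta_{pq}^2\lesssim1$. By Step 1, $W_2(XG)=0$.

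Apply (4.3), then (5.3) together with Lemma 4.2 a). Next, use Lemma 4.2 b) to replace $\varphi_K$ by $z$ on $|t|\le\delta$. By (4.2), each error is $\prec\delta^2$, so

$$
\mathcal W\Big(X\,\Pi_K\big(\chi(t/\delta)\,b\;{:}z^2{:}\,G_2\big)\Big)\prec\delta^2. \tag{5.4}
$$

Wick's formula gives

$$
{:}z^2{:}\,G_2={:}z^2G_2{:}+2\,{:}zG_1{:}+1 .
$$

Here the double contraction is $\sum\beta_{pq}/(\omega_p\omega_q)=1$, and

$$
G_1=\sum_{p\in B_+}\frac{\omega_p\,g_p\,e^{i(p\cdot x-\omega_pt)}}{\sqrt2\,|B_+|}+\sum_{q\in B_-}\frac{\omega_q\,\bar g_q\,e^{-i(q\cdot x-\omega_qt)}}{\sqrt2\,|B_-|}.
$$

For $p\in B_+\cup B_-$, the function $a_p=\chi(t/\delta)b(x)e^{-i(\omega_p-|p|)t}$ is an amplitude. For small $\eta$ and large $\Lambda$, it is supported in an exit tube in the direction $\hat p$. Proposition 4.4 therefore applies to the two parts of $\chi(t/\delta)b\,{:}zG_1{:}$, in its conjugate form for the second part.

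It also applies to $\chi(t/\delta)b\,{:}z^2G_2{:}$. In that case $\alpha$ consists of $(q,-)$, with $q\in B_-$, and of the two signed frequencies $q',q''$ of $z$. We take $c_\alpha=(\Lambda\omega_{q'}\omega_{q''})^{-1}$.

All these terms contribute $\prec\delta^3$. Only the double contraction remains in (5.4), and we obtain

$$
\int\frac1\delta\chi(t/\delta)\;\mathbb E\big[h\,D_t^*(X\Pi_Kb)\big]dt\prec\delta .
$$

*Step 3: Conclusion.* Let $\Lambda\to\infty$. The map $t\mapsto D_t^*(Xb)$ is continuous in $L^1(\mu)$, by continuity of the paths, strong continuity of $J$ and the moment bounds of Lemma 3.2. Hence $\mathbb E[hD_0^*(Xb)]=0$. Taking for $X$ an arbitrary polynomial in $Z(0)$ gives (2.3). ∎

### 5.4 Proof of Theorem 2.3

We may assume that $h$ is real. Cover the torus by finitely many discs $\mathsf D$ as in Section 5.1. Let $T_0$ be the largest of the corresponding times, and set $T_O=T_0+1$.

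For $|t|\le1$, Proposition 5.2 applies to $h_t=h\circ\Phi_t$ in each disc. By a partition of unity, $h_t$ is invariant under all smooth shifts of $\pi$. By Kolmogorov's zero-one law, it is a function of $\varphi$ alone.

Let $\Theta(\varphi,\pi)=(\varphi,-\pi)$, so that $\Phi_s\Theta=\Theta\Phi_{-s}$. If $t\pm s\in[-1,1]$, then

$$
h_{t+s}=h_{t+s}\circ\Theta=h_t\circ\Theta\circ\Phi_{-s}=h_{t-s}.
$$

Thus $h$ is a function of $\varphi$ that is invariant under the flow.

Let $e$ be an element of the real Fourier basis, and let $\psi$ be a smooth compactly supported function of finitely many modes of $\varphi$. By invariance, $\mathbb E[h\,\psi(\varphi(t))\langle e,\pi(t)\rangle]$ does not depend on $t$. Differentiating at $t=0$ and averaging over $\pi$ gives

$$
\mathbb E\big[h\,\big(\partial_e\psi-\psi\,\langle e,A\varphi+\lambda{:}\varphi^3{:}\rangle\big)\big]=0 .
$$

Given all the other modes, $y=\langle e,\varphi\rangle$ has a density $e^{-Q(y)}$, where $Q$ is a quartic polynomial with $Q'=\langle e,A\varphi+\lambda{:}\varphi^3{:}\rangle$. Take $\psi$ in product form. For almost every value of the other modes, we find

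$$
\int h\,(\psi_1e^{-Q})'\,dy=0\qquad\text{for all }\psi_1\in C_c^\infty(\mathbb R).
$$

So $h$ does not depend on $y$. This holds for every $e$, and $\mu$ is equivalent to the product measure $\mu_0$. The zero-one law shows that $h$ is constant. ∎

### 5.5 Proof of Theorem 2.4 and Corollary 2.6

Let $O=\{\gamma>0\}$ and $P_t=P^1_t$. Invariance is part of Proposition 3.1. By density, it suffices to show that $P_tf\rightharpoonup\mu(f)$ weakly in $L^2(\mu)$ for every real bounded $f$.

*Step 1: Weak limits are not dissipated.* This step is classical [Fo]. Since $0\le1-P_s^*P_s\le1$,

$$
\|(1-P_s^*P_s)P_tf\|^2\le\|P_tf\|^2-\|P_{t+s}f\|^2\longrightarrow0\qquad\text{as }t\to\infty .
$$

Hence any weak limit point $h$ of $P_tf$ satisfies $\|P_sh\|=\|h\|$ for all $s\ge0$. It is also bounded, with mean $\mu(f)$. We must show that it is constant.

*Step 2: $P_th$ ignores $O$.* Choose uniformly bounded functions $h_N$ of $\Pi_NZ$, smooth and compactly supported, converging to $h$ in measure. Put $h_N(t)=P_t^{N,1}h_N$ and fix $s>0$. By the energy identity and Proposition 3.1 b),

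$$
\varepsilon_N:=2\int_0^s\mathcal E_N(h_N(t))\,dt=\|h_N\|_{L^2(\mu_N)}^2-\|h_N(s)\|_{L^2(\mu_N)}^2\longrightarrow0 .
$$

For $b\in C_c^\infty(O)$ and a polynomial $X$, integration by parts gives

$$
\big|\mathbb E_{\mu_N}\big[h_N(t)(X\langle b,\pi\rangle-\partial_{(0,b)}X)\big]\big|\le\|X\|_{L^2(\mu_N)}\,\|b/\sqrt\gamma\|_{L^2}\,\mathcal E_N(h_N(t))^{1/2}.
$$

Thus $P_th$ satisfies (2.3) for almost every $t\le s$, and by continuity for every $t\le s$.

*Step 3: Removing the bath.* Let $d_N(t)=P_t^{N,c_N}h_N-h_N(t)$, with $c_N\in(0,1]$. It solves

$$
\partial_td_N=(\mathcal L_N+c_N\mathcal S_N)d_N-(1-c_N)\mathcal S_Nh_N(t),\qquad d_N(0)=0 .
$$

Therefore

$$
\frac12\frac d{dt}\|d_N\|^2\le-c_N\mathcal E_N(d_N)+\mathcal E_N(d_N)^{1/2}\mathcal E_N(h_N(t))^{1/2}\le\frac{\mathcal E_N(h_N(t))}{4c_N}.
$$

Choose $c_N\to0$ such that $\varepsilon_N/c_N\to0$. Then $d_N(s)\to0$, and Proposition 3.1 b) gives $P_sh=h\circ\Phi_s$.

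Since $s$ was arbitrary, $h\circ\Phi_t$ ignores $O$ for all $t\ge0$. Theorem 2.3, applied to $h\circ\Phi_{T_O}$, shows that $h$ is constant. This proves Theorem 2.4.

For Corollary 2.6, the generator is $\mathcal L+c(\mathsf Q-1)$. Here $\mathcal L$ generates the unitary group $f\mapsto f\circ\Phi_t$, $c>0$ is the Poisson rate, and $\mathsf Q$ is the orthogonal projection that averages over $\pi|_O$. Step 1 is unchanged. The energy identity then gives $\mathsf QP_th=P_th$ for all $t\ge0$. So $P_th$ ignores $O$, and by Duhamel's formula it equals $h\circ\Phi_t$. We conclude in the same way. ∎

## 6. Concluding remarks

**Rates and initial data.** The proof gives no rate of convergence. It also says nothing about initial laws that are singular with respect to $\mu$. Without geometric control, we do not expect a rate that is uniform over $L^2(\mu)$, because high frequency packets can follow rays that avoid $O$.

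**Other nonlinearities and dimension three.** The degree of the nonlinearity matters in Lemma 3.2, where the exponential tail of ${:}\varphi^2{:}$ gives all moments of the linearized flow. Higher degrees would need a substitute for this bound. In dimension three, the Gibbs measure is singular with respect to the Gaussian measure, so the proof of Lemma 4.2 no longer applies.

**The isolated system.** The set $O$ may be arbitrarily small, but it must be nonempty. We do not prove that the Hamiltonian flow itself is ergodic.
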